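# Set intersection in linear space below the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any family of sets of total size $N$ can be stored in $O(N)$ words so that the disjointness of any two of them can be decided in worst-case time $O(N^{1/2-\delta})$, for an absolute constant $\delta>0$. The intersection or difference of two sets can be reported in time $O(N^{1/2-\delta}(k+1)^{1/2+\delta})$, where $k$ is the output size. More generally, we improve the classical tradeoff $ST^2=O(N^2)$ between space $S$ and query time $T$ to $ST^{2+\varepsilon}=\tilde O(N^2)$, with one constant $\varepsilon>0$ for the whole range $N\le S\le N^2$. The results are unconditional and hold on the word RAM.

## 1. Introduction

We are given sets $A_1,A_2,\dots$ of total size $N$. We want to store them in linear space and evaluate set operations quickly in the worst case. The basic operation is the intersection of two sets.

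### Previous results

Bille, Pagh and Pagh [2] intersect two preprocessed sets of total size $n$ in expected time $O(n\log^2 w/w+k)$, where $w$ is the word size and $k$ is the output size. Eppstein, Goodrich, Mitzenmacher and Torres [5] improved this to $O(n\log w/w+k)$. If each set is preprocessed separately, $\Omega(n/w)$ time is necessary [2]. Polynomial savings therefore require preprocessing the family as a whole.

Cohen and Porat [4] obtained $O(N)$ space and $O(\sqrt{N(k+1)})$ query time, and asked whether the query time can be improved. For disjointness, space $S$ allows time $O(N/\sqrt S)$: tabulate all pairs of large sets and scan the small sets. The *Strong SetDisjointness Conjecture* of Goldstein, Kopelowitz, Lewenstein and Porat [8] says that this is optimal up to logarithmic factors. They single out the question "what is the smallest query time possible with linear space?" The conjecture is a standard source of conditional lower bounds; see [3] for a recent use.

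Alman and Vassilevska Williams [1] recently gave a data structure for $m$ sets over a universe of size $D\le m^{1/18}$, with space $O(m^2/D^{0.063})$ and query time $O(D^{0.437})$. Majdoddin [14] obtained savings of this kind up to $D\le m^{0.172}$, and Karingula and Lovett [11] simplified the underlying algorithm. After hashing the universe, [1] already contradicts the conjecture when $S$ is close to $N^2$, so we do not claim the first counterexample to it. However, these methods store encodings that are polynomially larger than the input. To our knowledge, the best query time in near-linear space has remained $\sqrt N$, up to logarithmic factors.

### New results

**Theorem 1.** There is an absolute constant $\varepsilon>0$ with the following property. For every family of total size $N$ and every $N\le S\le N^2$, there is a data structure of $O(S)$ words that, given $i$ and $j$, decides whether $A_i\cap A_j=\emptyset$ and whether $A_i\setminus A_j=\emptyset$ in time
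$$O\big((N/\sqrt S)^{1-\varepsilon}+\log^{1/\varepsilon}N\big).$$
In particular, space $O(N)$ allows time $O(N^{1/2-\varepsilon/2})$.

**Theorem 2.** Let $\delta=\varepsilon/4$. With $O(N)$ words of space, the elements of $A_i\cap A_j$ or of $A_i\setminus A_j$ can be listed in increasing order. Listing the first $k$ of them, or all of them if there are only $k$, takes time $O(N^{1/2-\delta}(k+1)^{1/2+\delta})$.

Queries are deterministic and always correct, and their time bounds are worst-case. Preprocessing is Las Vegas and takes expected polynomial time. The constant $\varepsilon$ given by our proof is extremely small, and we make no claim of practicality.

The main new tool is the following. Write $X_i$ for row $i$ of a matrix $X$.

**Theorem 3.** For every integer $c\ge1$ there is a constant $C$ with the following property. Let $g\ge 8$ be a power of $8$, let $m,D\ge g^C$, and let $X,Y\in\{0,1\}^{m\times D}$. There is a data structure of
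$$O(g^4\,mD+m^2/g^2)$$
words that returns any inner product $\langle X_i,Y_j\rangle$ in time $O(D/g^c)$.

The exponent $4$ does not depend on $c$. Thus the speedup can be an arbitrarily large power of the factor by which the input is expanded.

### Overview

At linear space, the hard instances have slightly more than $\sqrt N$ sets, each of size about $\sqrt N$. The table of all answers is then slightly too large. We divide it into blocks of pairs.

A query first determines which pairs of its block intersect inside a random sample of the universe. On the frequently occurring elements it uses Theorem 3. The sample is small enough to pay for the expansion $g^4$, and the speedup $g^c$ is large enough to pay for examining the whole block. On the other elements it uses inverted lists.

The remaining pairs have few common elements. Consider the map that takes a small piece of the universe to the remaining pairs that meet there. This map is cheap to evaluate, and each pair has few preimages. We answer the query by inverting it, using advice much smaller than the block.

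Several ingredients are known. Lemma 4 is a form of Schönhage's identity [16], in the regime of long inner dimension studied by Lotti and Romani [13]. The idea of recovering an output from a shared table by subtracting a correction comes from [1, 11]. We use Nisan–Wigderson designs [15] to make that correction cheap to store. Lemma 5 is a simple variant of Hellman–Fiat–Naor function inversion [10, 6], which was applied to 3SUM-indexing in [9, 12]. We prove these lemmas in full.

## 2. Conventions

We use a word RAM whose words have logarithmically many bits in the input size. Input sets are nonempty, and elements are renamed in order as integers in $[N]=\{1,\dots,N\}$. The original names can be kept in an array. We write $\log$ for $\log_2$.

We use three standard facts.

* Static dictionaries can have linear space and constant worst-case lookup time [7]. In particular, we can test $x\in A_i$ in constant time using $O(N)$ words.
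* Two $b\times b$ zero-one matrices can be multiplied over the integers in time $O(b^{\log 7})=O(b^{3-1/6})$ [17].
* (Chernoff.) A sum of independent variables in $[0,\beta]$ with mean at most $\nu$ exceeds $2\nu$ with probability at most $e^{-\nu/(3\beta)}$.

## 3. Inner products with small expansion

### 3.1 A multiplication scheme

A *scheme of format $(n,d)$ with $R$ products and sparsity $\sigma$* consists of integer linear forms $u_r,v_r$ and integers $w_{o,r}$, for $r\in[R]$ and $o\in[n]^2$, such that
$$\langle X_i,Y_j\rangle=\sum_r w_{(i,j),r}\,u_r(X)\,v_r(Y)$$
for all $n\times d$ matrices $X,Y$. For each $o$, at most $\sigma$ of the numbers $w_{o,r}$ may be nonzero.

The tensor product of two schemes has forms $u_r\otimes u'_s$ and $v_r\otimes v'_s$, and coefficients $w_{o,r}w'_{o',s}$. It is again a scheme, and all four parameters multiply.

**Lemma 4.** For every $n\ge2$ and $d=n^{2n-1}$, there is a scheme of format $(n,d)$ with $8nd$ products and sparsity $8d$.

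*Proof.* On $\{0,\dots,n\}$, let $e_i$ be the indicator of $i$, and put $\Delta_i=e_i-e_0$. For $i,j\in[n]$, define functions on $\Omega=\{0,\dots,n\}^2$ by
$$F_i(a,b)=\Delta_i(a),\qquad G_j(a,b)=\Delta_j(b),$$
$$P_{(i,j)}(a,b)=\Delta_i(a)e_j(b),\qquad Q_{(i,j)}(a,b)=e_i(a)\Delta_j(b).$$
Each $\Delta_i$ sums to zero, and $\sum_a\Delta_i(a)e_{i'}(a)=\mathbf 1[i=i']$ for $i,i'\in[n]$. Hence
$$\sum_\Omega F_iG_j=\sum_\Omega F_iQ_o=\sum_\Omega P_oG_j=0,\qquad \sum_\Omega P_oQ_{o'}=\mathbf 1[o=o'].\tag{1}$$

Index the columns by pairs $(l,\kappa)$, where $l\in[n]$ and $\kappa=(\kappa_t)_{t\in[n]\setminus\{l\}}$ with $\kappa_t\in[n]^2$. There are $n\cdot n^{2(n-1)}=d$ such pairs. For $\omega\in\Omega^n$, set
$$u_\omega(X)=\sum_{i,l,\kappa}X_{i,(l,\kappa)}\,F_i(\omega_l)\prod_{t\ne l}P_{\kappa_t}(\omega_t),$$
$$v_\omega(Y)=\sum_{j,l,\kappa}Y_{j,(l,\kappa)}\,G_j(\omega_l)\prod_{t\ne l}Q_{\kappa_t}(\omega_t).$$
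We claim that for all $i,j,l\in[n]$,
$$\sum_{\omega:\ \omega_l=(i,j)}u_\omega(X)v_\omega(Y)=\sum_\kappa X_{i,(l,\kappa)}Y_{j,(l,\kappa)}.\tag{2}$$

The coefficient of $X_{i',(l',\kappa')}Y_{j',(l'',\kappa'')}$ on the left factors over the $n$ coordinates of $\omega$. If $l'\ne l$, coordinate $l'$ is summed over all of $\Omega$. Its factor has the form $\sum FG$ or $\sum FQ$, which is zero by (1). Likewise, if $l''\ne l$, coordinate $l''$ gives a zero factor. If $l'=l''=l$, coordinate $l$ gives $\mathbf 1[i'=i,\ j'=j]$, and the other coordinates give $\mathbf 1[\kappa'=\kappa'']$. This proves (2).

Summing (2) over $l$ gives a scheme with $w_{o,\omega}=|\{l:\omega_l=o\}|$. It has
$$(n+1)^{2n}=(1+1/n)^{2n}\,nd<8nd$$
products, and sparsity at most $n(n+1)^{2n-2}<8d$. Add zero products to make their number exactly $8nd$. ∎

### 3.2 Proof of Theorem 3

Constants in this subsection may depend on $c$. All arithmetic is modulo the least power of two exceeding $D$. This determines the inner products exactly.

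**Parameters.** Write $g=8^t$. Let $n_0=8^{c+4}$, $d_0=n_0^{2n_0-1}$ and $R_0=8n_0d_0$. The $t$-th tensor power of the scheme of Lemma 4 for $n_0$ has format $(n,d)$, sparsity $gd$, and $R$ products, where
$$n=g^{c+4},\qquad d=d_0^t,\qquad R=R_0^t=gnd.$$
Denote its coefficients by $w_{o,r}$. Since $R$ is a power of two, say $R=2^\ell$, we index its products by $\{0,1\}^\ell$. Put
$$L=gR/n^2=g^2d/n.$$
This is an integer, and $L\le R$.

**A design.** Let $\Lambda=R_0\ell$. There are sets $W_1,\dots,W_L\subseteq[\Lambda]$ of size $\ell$ with
$$2^{|W_a\cap W_{a'}|}\le g\qquad(a\ne a').\tag{3}$$
To see this, split $[\Lambda]$ into $\ell$ parts of size $R_0$, and let each $W_a$ take one independent uniform point from each part. Two given sets share at least $3t$ points with probability at most $2^\ell R_0^{-3t}=R^{-2}$. There are fewer than $R^2/2$ pairs, so (3) holds with probability at least $1/2$.

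Let $E=2^\Lambda=R^{R_0}$. All of $n,d,R,L,E$ are $g^{O(1)}$. For $\alpha\in\{0,1\}^\Lambda$, let $\alpha_a\in\{0,1\}^\ell$ be its restriction to $W_a$. An *$a$-cube* is a subset of $\{0,1\}^\Lambda$ obtained by fixing all bits outside $W_a$. There are $E/R$ such cubes for each $a$. On each of them, $\alpha\mapsto\alpha_a$ is a bijection onto $\{0,1\}^\ell$.

**Tiles and groups.** Pad with zeros so that $d^2$ divides $D$ and $gE$ divides $m$. For large enough $C$, this at most doubles each dimension.

A *tile* consists of $n^2$ consecutive rows. We use the tensor square of our scheme, which has format $(n^2,d^2)$ and products indexed by pairs $r,s\in\{0,1\}^\ell$. Cut a tile $T$ of $X$ into $D/d^2$ chunks of $d^2$ columns. Let $u_{r,s}(T)$ be the vector of length $D/d^2$ obtained by applying the left form of product $(r,s)$ to each chunk. Define $v_{r,s}(T')$ in the same way for a tile $T'$ of $Y$, using the right forms.

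Each pair consisting of a row of $T$ and a row of $T'$ corresponds to two indices $o,o'\in[n]^2$. The inner product of these rows is
$$\sum_{r,s}w_{o,r}\,w_{o',s}\,\langle u_{r,s}(T),v_{r,s}(T')\rangle.\tag{4}$$

Divide each matrix into *groups* of $gE$ rows. A group has $gE/n^2=L\cdot E/R$ tiles. Assign its tiles bijectively to the pairs $(a,K)$, where $a\in[L]$ and $K$ is an $a$-cube. Within a given group of $X$, let $X^a(\alpha)$ be the tile assigned to $a$ and the $a$-cube containing $\alpha$. Define $Y^b(\beta)$ likewise.

**The shared table.** For every group of $X$ and every group of $Y$, store the $E^2$ numbers
$$H(\alpha,\beta)=\sum_{a,b\in[L]}\big\langle u_{\alpha_a,\beta_b}(X^a(\alpha)),\ v_{\alpha_a,\beta_b}(Y^b(\beta))\big\rangle,\qquad \alpha,\beta\in\{0,1\}^\Lambda.\tag{5}$$
These tables take $(m/(gE))^2E^2=m^2/g^2$ words.

**Decoding.** A *probe of type $a$* is specified by an $a$-cube $K$ and an index $o\in[n]^2$. We regard it as the function $\varphi$ with $\varphi(\alpha)=w_{o,\alpha_a}$ on $K$ and $\varphi=0$ elsewhere. There are $L(E/R)n^2=gE$ probes in all.

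For a probe $\varphi$ and any $a\in[L]$, let $\rho_a(\varphi)=\{\alpha_a:\varphi(\alpha)\ne0\}$. Then
$$|\rho_a(\varphi)|\le\begin{cases}gd&\text{if $\varphi$ has type $a$},\\ g&\text{otherwise}.\end{cases}\tag{6}$$
The first bound is the sparsity of the scheme. The second follows from (3): on an $a'$-cube, only the bits of $\alpha_a$ in $W_a\cap W_{a'}$ vary.

Suppose the queried rows lie in tiles $T,T'$, assigned to $(a^*,K)$ and $(b^*,K')$, and correspond to $o,o'$. Let $\varphi$ be the probe of type $a^*$ given by $(K,o)$. Let $\psi$ be the probe of type $b^*$ given by $(K',o')$. Substitute (5) and collect terms according to $r=\alpha_a$ and $s=\beta_b$. Bilinearity gives
$$\sum_{\alpha,\beta}\varphi(\alpha)\psi(\beta)H(\alpha,\beta)=\sum_{a,b}I_{a,b},\tag{7}$$
where
$$I_{a,b}=\sum_{r\in\rho_a(\varphi)}\ \sum_{s\in\rho_b(\psi)}\big\langle U(\varphi,a,r,s),\,V(\psi,b,r,s)\big\rangle$$
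and
$$U(\varphi,a,r,s)=\sum_{\alpha:\,\alpha_a=r}\varphi(\alpha)\,u_{r,s}(X^a(\alpha)),\qquad V(\psi,b,r,s)=\sum_{\beta:\,\beta_b=s}\psi(\beta)\,v_{r,s}(Y^b(\beta)).$$
The vectors $U$ depend only on the group of $X$, and the vectors $V$ only on the group of $Y$. For the probes' own types,
$$U(\varphi,a^*,r,s)=w_{o,r}\,u_{r,s}(T),\qquad V(\psi,b^*,r,s)=w_{o',s}\,v_{r,s}(T').\tag{8}$$
By (4), the desired inner product is therefore $I_{a^*,b^*}$. The query computes the left side of (7) and subtracts all the other terms $I_{a,b}$.

**Space for the corrections.** For each group of $X$, store:

* $u_{r,s}(T)$ for all tiles $T$ and all $r,s$. These are $L(E/R)R^2=LER$ vectors.
* $U(\varphi,a,r,s)$ for all probes $\varphi$, all $a$ other than the type of $\varphi$, all $r\in\rho_a(\varphi)$, and all $s$. By (6), these are at most $gE\cdot L\cdot g\cdot R=g^2LER$ vectors.

Store the symmetric data for each group of $Y$. Together with (8), this supplies every vector that a query needs. Since $LR=g^3d^2$, one group takes at most
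$$2g^2LER\cdot D/d^2=2g^4\cdot gE\cdot D$$
words. Over all groups this is $O(g^4mD)$. The probes, the sets $\rho_a(\varphi)$, and the addresses of vectors within a group are kept in common tables of size $g^{O(1)}$.

**Query time.** By (6), the terms $I_{a,b}$ with $(a,b)\ne(a^*,b^*)$ contain at most
$$2(gd)(Lg)+(Lg)^2=\frac{2g^4d^2}{n}+\frac{g^6d^2}{n^2}\le\frac{3d^2}{g^c}$$
inner products in total. Each has length $D/d^2$, so they cost $O(D/g^c)$. The left side of (7) costs $O(E^2)$.

Choose $C$ so large that, in addition, $E^2\le g^{C-c}$ and the common tables have size at most $g^C$. The theorem follows. ∎

## 4. Compressing a block of answers

### 4.1 Function inversion

**Lemma 5.** Let $M,\mu,\ell$ be positive integers with $M\ge2\mu(\ell+1)^2$. Let $\mathcal F$ be a family of functions $F:[M]\to[2M]$, each taking every value at most $\mu$ times. Put $\lambda=\lceil\ln(2M|\mathcal F|)\rceil$.

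There is a common table of $O(\mu\ell\lambda M)$ words, and advice of $O(\lambda M/\ell)$ words for each $F\in\mathcal F$, with which one can decide whether a given $y$ is in the image of $F$. This takes $O(\mu\ell^3\lambda)$ evaluations of $F$ and $O(\mu\ell^3\lambda)$ additional time.

*Proof.* Let $p=\lfloor M/(2\mu(\ell+1)^2)\rfloor\ge1$. A *trial* uses a uniformly random function $h:[2M]\to[M]$, stored in the common table, and independent uniform points $x_1^0,\dots,x_p^0\in[M]$. Form $p$ chains by
$$x_a^{t+1}=h(F(x_a^t)),\qquad 0\le t<\ell.$$
The advice is a dictionary mapping each endpoint $x_a^\ell$ to its start $x_a^0$. If several chains have the same endpoint, keep only one.

Given $y$, compute $y_1=h(y)$ and $y_{t+1}=h(F(y_t))$ for $1\le t<\ell$. Whenever one of $y_1,\dots,y_\ell$ is a stored endpoint, recompute its chain and test each point for being a preimage of $y$. This takes $O(\ell^2)$ evaluations and has no false positives.

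Fix $F$ and $x$. For $a\in[p]$ and $0\le t<\ell$, let $\mathcal E_{a,t}$ be the event that

1. $x_a^t=x$, and the values $F(x_a^0),\dots,F(x_a^\ell)$ are distinct; and
2. no point of another chain is mapped by $F$ to one of these values.

These events are disjoint, since in each of them $x$ occurs exactly once among all chains. On $\mathcal E_{a,t}$, chain $a$ is stored, and the query $y=F(x)$ succeeds because $y_{\ell-t}=x_a^\ell$.

Each sequence of $\ell+1$ points with distinct $F$-values occurs as chain $a$ with probability $M^{-\ell-1}$. At least $(M-\mu\ell)^\ell$ such sequences have $x$ in position $t$. So condition 1 has probability at least $(1-\mu\ell^2/M)/M\ge1/(2M)$.

Condition on such a chain. Call a point *bad* if its $F$-value occurs on that chain; there are at most $\mu(\ell+1)$ bad points. Reveal the other chains point by point. Until a bad point appears, each new point either repeats an earlier point of these other chains or is freshly uniform. Thus condition 2 fails with probability at most $p\mu(\ell+1)^2/M\le1/2$.

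One trial therefore succeeds with probability at least
$$\frac{p\ell}{4M}\ge\frac{\ell}{16\mu(\ell+1)^2}\ge\frac1{64\mu\ell}.$$
Use $64\mu\ell\lambda$ independent trials. With probability at least $1/2$, every pair $(F,x)$ succeeds in some trial. Preprocessing checks this and restarts otherwise. The space and time bounds follow. ∎

### 4.2 The block lemma

A *block* consists of $B$ *pairs*, $B$ *cells*, and a relation saying which pairs *hit* which cells. In our applications the cells partition part of the universe, and a pair of sets hits a cell if the sets have a common element there.

A *scan* lists the pairs of the block that hit a given cell. A *test* decides whether one given pair hits one given cell.

**Lemma 6.** Let $\mu\ge\log N$ and $8\mu^7\le B\le N$ be integers. Suppose we have $O(N^2)$ blocks. In each, some pairs are designated *light*, and every light pair hits at most $\mu$ cells.

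There is a data structure with $O(B/\mu)$ words per block and $O(\mu^8B)$ common words that does the following. Given a block, the list of its light pairs, and one light pair, it decides whether that pair hits any cell. It uses $O(\mu^{14})$ scans, at most $B/\mu$ tests, and $O(\mu^{14}B)$ additional time.

*Proof.* Call a cell *crowded* if more than $\mu^2$ light pairs hit it. A block has at most $B/\mu$ crowded cells. Store their names, and test the queried pair against each of them.

Let $M=B\mu^2$ and identify $[M]$ with $[B]\times[\mu^2]$. Number the pairs of the block from $1$ to $B$. For $x=(e,r)$, let $F(x)$ be the $r$-th smallest light pair that hits cell $e$. If there is no such pair, let $F(x)=M+x$.

The function $F$ takes every value at most $\mu$ times. Given the list of light pairs, it can be evaluated with one scan and $O(B)$ further time. Every pair in its image hits a cell, and every light pair that hits an uncrowded cell is in its image. So it remains to decide membership in the image.

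Apply Lemma 5 to these functions with $\ell=\mu^4$. Its hypothesis holds because $2\mu(\ell+1)^2\le8\mu^9\le M$. Also $\lambda=O(\log N)=O(\mu)$. The advice has $O(B/\mu)$ words per block, the common table has $O(\mu^8B)$ words, and a query makes $O(\mu^{14})$ evaluations. ∎

We cannot afford to store the list of light pairs. Each query will recompute it.

## 5. Proof of Theorem 1

Let $C$ be the constant of Theorem 3 for $c=9000$, and put
$$\varepsilon=\frac1{C+20000},\qquad q=\sqrt S,\qquad z=N/q.$$
Then $1\le z\le q$ and $qz=N$. Let $g$ be the largest power of $8$ with $g\le z^\varepsilon$. We aim for query time $O(z/g)=O(z^{1-\varepsilon})$.

### 5.1 Reduction to medium sets

Call a set *small* if its size is at most $z/g$, *large* if its size exceeds $zg$, and *medium* otherwise.

A query involving a small set takes $O(z/g+1)$ time. For an intersection, scan the small set and use membership tests. A difference $A_i\setminus A_j$ is nonempty if $|A_i|>|A_j|$. Otherwise $A_i$ is small, and we scan it.

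There are at most $q/g$ large sets and at most $qg$ sets that are not small. Tabulate the answers for all pairs consisting of a large set and a set that is not small, in both orders. This takes $O(S)$ words.

If $g<20\log N$, then $z=O(\log^{1/\varepsilon}N)$. In this case use the construction above with $1$ in place of $g$. There are then no medium sets, and the query time is $O(z)$. So from now on assume
$$g\ge20\log N,\qquad q\ge z\ge g^{C+20000}.\tag{9}$$

Only pairs of medium sets remain. Number these sets $A_1,\dots,A_m$, adding empty sets so that $qg\le m\le2qg$ and $g^{4500}$ divides $m$. Note that $m\le 2N$.

Let $\deg(x)$ be the number of these sets containing $x$. Call $x$ *rare* if $\deg(x)\le q/g^{44}$, and *frequent* otherwise. We search for rare and frequent common elements separately.

The random choices below must avoid $O(N^2)$ bad events, each of probability at most $e^{-g}\le N^{-20}$. Preprocessing checks for these events and resamples if one occurs.

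### 5.2 Rare common elements

Put $\mu=g^3$ and $B=g^{44}$. Partition $[m]$ into intervals $J$ of length $B$. The blocks are the sets of pairs $\{i\}\times J$.

For each rare $x$ and each $J$, let $J(x)=\{j\in J:x\in A_j\}$. Store the nonempty lists $J(x)$ in a dictionary, using $O(N)$ words.

**Overloaded blocks.** The *load* of the block $\{i\}\times J$ is the sum of $|J(x)|$ over the rare elements $x\in A_i$. The total load of all blocks is
$$\sum_{x\text{ rare}}\deg(x)^2\le Nq/g^{44}.$$
Hence at most $Nq/(zg^{45})=S/g^{45}$ blocks have load greater than $zg$. Store all $B$ answers for each of them, using $O(S/g)$ words. We now consider only the other blocks.

**Cells.** Assign each rare element independently and uniformly to one of $B$ cells. A pair $(i,j)$ hits a cell if the cell contains an element of $A_i\cap A_j$. Store the rare elements of each $A_i$ grouped by cell. This takes $O(N+mB)=O(N)$ words.

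To scan a cell for the block $\{i\}\times J$, read $J(x)$ for each $x\in A_i$ in that cell. The cost is proportional to the sum of $1+|J(x)|$ over these $x$. This is a sum of independent variables in $[0,B+1]$ with mean at most $2zg/B$. By the Chernoff bound and (9), it exceeds $4zg/B$ with probability at most $e^{-g}$. We may thus assume that every scan, and hence every test, costs $O(zg/B)$. Repetitions in the output of a scan are harmless, since we can mark the pairs in an array of length $B$.

**Light pairs.** The *sample* consists of the first $B/g^2$ cells. Call a pair *light* if it hits no sample cell. A pair with more than $\mu$ rare common elements is light with probability at most $(1-g^{-2})^\mu\le e^{-g}$. So we may assume that every light pair hits at most $\mu$ cells.

Apply Lemma 6. Its space is $O(m^2/\mu+\mu^8B)=O(S)$.

**Query.** Scan all sample cells for the block containing $(i,j)$. This determines its light pairs in time
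$$O\big((B/g^2)(zg/B)+B\big)=O(z/g).$$
If $(i,j)$ is not light, the sets intersect. Otherwise Lemma 6 decides whether they have a rare common element, in time
$$O\Big(\big(\mu^{14}+B/\mu\big)\frac{zg}{B}+\mu^{14}B\Big)=O\big(z/g+g^{86}\big)=O(z/g).$$

### 5.3 Frequent common elements

There are at most $Ng^{44}/q=zg^{44}$ frequent elements. Let $X$ and $Y$ both be the incidence matrix of the sets on these elements, padded with zero columns to width $D=\lceil zg^{44}\rceil$.

We do not store these matrices. The argument uses only that they are $m\times D$ zero-one matrices whose entries can be read in constant time. We must decide whether $\langle X_i,Y_j\rangle>0$.

Put $\mu=g^{50}$, $b=g^{4500}$ and $B=b^2$. The blocks are the sets $I\times J$, where $I$ and $J$ come from the partition of $[m]$ into intervals of length $b$.

**Cells.** Assign each column independently and uniformly to one of $B$ cells. Store the list of columns in each cell, using $O(D+B)=O(N)$ words. By the Chernoff bound and (9), we may assume that each cell has at most $2D/B$ columns. A pair $(i,j)$ hits a cell if $X_{i,x}=Y_{j,x}=1$ for some column $x$ in the cell.

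A test costs $O(D/B)$. For a scan, restrict $X$ to the rows $I$, restrict $Y$ to the rows $J$, and restrict both to the columns of the cell. Multiply the first matrix by the transpose of the second. Since $D\ge b^3$, this takes $O(D/b^3)$ products of $b\times b$ matrices. With Strassen's algorithm, a scan costs
$$O(D/b^{1/6})=O(z/g^{706}).$$

**Light pairs.** The sample consists of the first $B/g^{49}$ cells. A pair is light if it hits no sample cell. A pair with $\langle X_i,Y_j\rangle>\mu$ is light with probability at most $(1-g^{-49})^\mu\le e^{-g}$. So we may again assume that every light pair hits at most $\mu$ cells. Apply Lemma 6, using $O(m^2/\mu+\mu^8B)=O(S)$ words.

The sample has at most $D'=\lceil2D/g^{49}\rceil=\Theta(z/g^5)$ columns. Restrict $X$ and $Y$ to these columns and pad to width $D'$. By (9), $m,D'\ge g^C$. Build the structure of Theorem 3 for the restricted matrices, with $c=9000$. Its space is
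$$O(g^4mD'+m^2/g^2)=O\big(g^4\cdot qg\cdot z/g^5+q^2\big)=O(N+S)=O(S).$$

**Query.** Use Theorem 3 on all $B=g^{9000}$ pairs of the block containing $(i,j)$. A pair is light exactly when the returned value is zero. This determines the light pairs in time
$$O(B\cdot D'/g^{9000})=O(z/g^5).$$
If $(i,j)$ is not light, then $\langle X_i,Y_j\rangle>0$. Otherwise Lemma 6 decides the question in time
$$O\Big(\mu^{14}\frac{z}{g^{706}}+\frac B\mu\cdot\frac DB+\mu^{14}B\Big)=O\big(z/g^6+g^{9700}\big)=O(z/g).$$

This completes the proof for intersections.

### 5.4 Differences

For each medium set $A_i$ that has a rare element, choose and store one such element $x_i$. For every medium $A_j$ containing $x_i$, store whether $A_i\setminus A_j$ is empty. This takes $O(mq/g^{44})=O(S)$ words. For every other $j$, the difference contains $x_i$. All these queries take constant time.

If $A_i$ has no rare element, use a second copy of Section 5.3. Keep $X$ as before, and for frequent $x$ set $Y_{j,x}=1$ exactly when $x\notin A_j$. Entries are still readable in constant time, and $A_i\setminus A_j\ne\emptyset$ if and only if $\langle X_i,Y_j\rangle>0$.

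All parts of the structure can be built and checked in expected polynomial time. This proves Theorem 1. ∎

## 6. Reporting

*Proof of Theorem 2.* Consider a family of total size $\nu\ge2$, with its sets and elements renamed into $[\nu]$. Theorem 1 gives an emptiness structure for it with $O(\nu\log\nu)$ bits and query time $O(\nu^{1/2-2\delta})$. We arrange such structures in a tree.

**The tree.** The *weight* of an element is the number of sets containing it. Put $N_0=N$ and $N_{h+1}=N_h^{1-\delta}$. Each node is an interval of the universe, and the root is the whole universe. Single elements are leaves. Every other node at depth $h$ will have weight at most $N_h$.

Split such a node greedily, from left to right, into maximal intervals of weight at most $N_{h+1}$. An element heavier than $N_{h+1}$ forms its own interval. Any two consecutive children have total weight greater than $N_{h+1}$. So a node of weight $\nu$ has at most $1+2\nu/N_{h+1}=O(N_h^\delta)$ children.

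Internal nodes occur only while $N_h\ge2$, and in that range $N_{h+1}\le2^{-\delta}N_h$. Consequently the number of nodes at depth $h$ is at most $1+2\sum_{h'\le h}N/N_{h'}=O(N/N_h)$.

**Space.** Each internal node stores the emptiness structure for the nonempty restrictions of the sets to its interval, using local names. It also stores a dictionary that maps a local set name and a child to the name of that set in the child, whenever the restriction is nonempty. Child intervals are stored relative to the parent interval. Subtrees are laid out contiguously and addressed by relative offsets.

A node of weight $\nu$ at depth $h$ thus uses $O(\nu\log N_h)$ bits. Since $\log N_h=(1-\delta)^h\log N$, the total is $O(N\log N)$ bits, or $O(N)$ words.

**Query.** Test the root. Then search the tree from left to right, entering only nodes that contain an output element. A child is tested with its emptiness structure. If the child is a leaf, or one of the two restricted sets is empty, the parent's dictionary already gives the answer.

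Testing all children of a node at depth $h$ costs $O(N_h^\delta\cdot N_h^{1/2-2\delta})=O(N_h^{1/2-\delta})$. To report $k\ge1$ elements we enter $O(\min\{k,N/N_h\})$ nodes at depth $h$. The total time is
$$O\Big(\sum_h\min\{k,N/N_h\}\,N_h^{1/2-\delta}\Big)=O\big(N^{1/2-\delta}k^{1/2+\delta}\big),$$
because the terms decrease geometrically on both sides of $N_h=N/k$. An empty output is detected at the root. ∎

Two standard applications follow.

**Corollary 7.**

1. A graph with $N$ edges and no isolated vertices can be stored in $O(N)$ words so that one can decide in time $O(N^{1/2-\delta})$ whether two given vertices are at distance at most two.
2. Documents of total length $N$ can be stored in $O(N)$ words so that one can decide in time $O(|P|+|Q|+N^{1/2-\delta})$ whether some document contains both of two given strings $P$ and $Q$.

*Proof.* For the first claim, apply Theorem 1 to the closed neighborhoods.

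For the second, a generalized suffix tree maps each string, in time linear in its length, to an interval of the sorted list of suffixes. Build a balanced tree of degree $\lceil N^{\delta/2}\rceil$ over this list. It has constant depth. Give each node the set of documents that have a suffix below it, and apply Theorem 1 to these sets, whose total size is $O(N)$. Each interval is a union of $O(N^{\delta/2})$ nodes. So $O(N^\delta)$ disjointness queries suffice, each of cost $O(N^{1/2-2\delta})$. ∎

## 7. What remains open

We have shown that the optimal query exponent for two-set disjointness in linear space is less than $1/2$, but we have not determined it. Our linear-space structure does not count $|A_i\cap A_j|$, because the inversion step looks for a single common element. It also does not improve the $O(N^{1-1/d})$ bound for $d$-wise disjointness [8] when $d\ge3$. A multilinear analogue of Theorem 3 would be the natural next step there.
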